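\documentclass[11pt, oneside, reqno]{amsart}

\usepackage{amssymb,amsfonts,enumerate}
\usepackage[letterpaper, margin=1in]{geometry}
\usepackage{parskip}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cW}{\mathcal W}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title[Generic Regularity for the Power-Law Hele-Shaw Problem]{Generic Regularity for the Power-Law Hele-Shaw Problem with Point Injection}
\author{Claude}
\date{Autonomous unpublished manuscript}

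\begin{abstract}
We consider the Hele-Shaw flow of a power-law fluid injected at a point, in any dimension $n\ge2$ and from a general bounded initial domain. The pressure is $q$-harmonic, and for $q\neq2$ the Baiocchi transform no longer reduces the flow to an obstacle problem. We prove that there is a unique global weak solution, and that all of its moving fronts are $C^\infty$ outside a single closed $(n-1)$-rectifiable set of locally finite measure. At almost every time the singular set is $\cH^{n-2}$-null. In particular, planar fronts are smooth at almost every time.
\end{abstract}

\maketitle

\section{Introduction}
This paper concerns the one-phase Hele-Shaw problem with point injection for a non-Newtonian fluid. When a liquid whose viscosity is a power of the shear rate is pushed into a thin gap, its averaged velocity is a power of the pressure gradient. This is the basic model for the injection moulding of polymers, and the same law describes non-Darcy filtration. As the liquid spreads, different parts of the front collide along weld lines and enclose pockets that later close. We ask how large the resulting singular set can be.

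For a fluid region $\Omega(t)\subset\R^n$ with front $\Gamma(t)$, the equations are
\begin{equation}\label{eq:HS}
\left\{
\begin{array}{ll}
\mathbf u=-|\nabla p|^{q-2}\nabla p, & \text{in } \Omega(t),\\[2pt]
\Div \mathbf u=\delta_0, & \text{in } \Omega(t),\\[2pt]
p=0, & \text{on } \Gamma(t),\\[2pt]
V=\mathbf u\cdot \mathbf n, & \text{on } \Gamma(t).
\end{array}
\right.
\end{equation}
The unknowns $\mathbf u$ and $p$ are the velocity and the pressure, and $V$ is the speed of the front along its outer normal $\mathbf n$. The fluid is Newtonian for $q=2$, shear-thinning for $q>2$, and shear-thickening for $1<q<2$.

\subsection{Main results}
Throughout, $n\geq2$, $1<q<\infty$, and the initial region $\Omega_0$ is a bounded connected open set with $0\in\Omega_0$ and $|\partial\Omega_0|=0$. Its shape and topology are otherwise arbitrary. In $U:=\R^n\setminus\overline{\Omega_0}$ the flow is described by its \emph{arrival time} $T$. The wet region, the moving front and the dry region in $U$ are
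\[
\Omega(t)=\{T<t\},\qquad \Gamma(t)=\{T=t\},\qquad K(t)=\{T\ge t\}.
\]

\begin{theorem}[Global well-posedness]\label{thm:gwp}
Problem \eqref{eq:HS} has a unique weak solution for all $t>0$, in the sense of Definition~\ref{def:weak}. The pressure is nondecreasing in time, $0<T<\infty$ in $U$, and
\begin{equation}\label{eq:loglip}
|\nabla\log T(x)|\le \frac{C(n,q)}{\dist(x,\Omega_0)}.
\end{equation}
\end{theorem}

We call $x_0\in U$ \emph{regular} if the following holds near $(x_0,T(x_0))$ in suitable coordinates. The wet region is $\{x_n>h(x',t)\}$, where $h$ and all its $x'$-derivatives are Lipschitz. In this region all spatial derivatives of $p$ are bounded and $|\nabla p|$ is bounded below. Near such a point \eqref{eq:HS} holds pointwise for almost every $t$. The remaining points of $U$ form the \emph{singular set} $\Sigma$. It is closed in $U$, and it collects the singular points of all the fronts.

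\begin{theorem}[Main theorem]\label{thm:main}
The solution of Theorem~\ref{thm:gwp} has the following properties.
\begin{enumerate}[(1)]
\item $\Sigma$ is bounded and countably $(n-1)$-rectifiable, and it has locally finite $\cH^{n-1}$ measure in $U$.
\item For $\cH^{n-1}$-almost every $x\in\Sigma$, the dry region $K(T(x))$ has Lebesgue density zero at $x$.
\item $\cH^{n-2}(\Sigma\cap\Gamma(t))=0$ for almost every $t>0$.
\end{enumerate}
\end{theorem}

Two planar fronts meeting head on have $T=-|x_n|$ and a singular hyperplane. Thus neither the dimension $n-1$ nor the Lipschitz regularity of $T$ can be improved by a local argument. In the dimension of a Hele-Shaw cell, the theorem gives generic regularity.

\begin{corollary}[Generic regularity in the plane]\label{cor:plane}
If $n=2$, the moving front $\Gamma(t)$ is a $C^\infty$ curve for almost every $t$. If in addition $\Omega_0$ satisfies a uniform interior ball condition, then $\Gamma(t)$ is the whole free boundary. In that case, outside a bounded, relatively closed null set of times in $(0,\infty)$, the free boundary is a finite union of disjoint smooth Jordan curves.
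\end{corollary}

\subsection{Relationship with previous work}
Our starting point is the paper of Liang \cite{Liang}, who proved global well-posedness of \eqref{eq:HS} for $n=q=2$ and star-shaped Lipschitz data by means of a comparison principle and a parabolic regularization. Star-shapedness is preserved, so collisions do not occur there. The same is true in the settings of Choi--Jerison--Kim \cite{CJK} and Dong--Gancedo--Nguyen \cite{DGN}.

For general data and $q=2$, the regularity theory rests on the fact that $\int_0^tp\,ds$ solves the obstacle problem \cite{EJ}. Caffarelli \cite{Caf77,Caf98} showed that every free boundary point is either regular or a point of zero density for the dry region, and that the singular points lie in $C^1$ manifolds. Monneau \cite{Mon} proved generic regularity in the plane. Figalli--Ros-Oton--Serra \cite{FRS} extended it to $n\le4$ and bounded the dimension of the planar singular times by $1/4$. Recently Collins--Kim--Munoz \cite{CKM} proved Lipschitz continuity of the arrival time, and described the singularities in space-time, for Newtonian flows with a source term.

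Theorem~\ref{thm:main} extends Monneau's theorem to every $q$. It also extends Caffarelli's alternative and the rectifiability of the singular set, up to an $\cH^{n-1}$-null set. To our knowledge, no regularity theorem for the front of \eqref{eq:HS} with general data was available for any $q\ne2$. For $q=2$ the results above are stronger than ours. For $q\neq2$ we do not determine whether the null set in part (2) is empty, or whether generic regularity holds when $n\ge3$.

\subsection{New challenges and main ideas}
Write $A(\xi)=|\xi|^{q-2}\xi$. The integrated flux $\int_0^tA(\nabla p)\,ds$ has divergence $\rho=\chi_{\Omega(t)}$ in $U$, but for $q\ne2$ it need not be a gradient. The semiconvexity estimate and the monotonicity formulas of the obstacle problem are therefore lost. Our substitute is the identity
\[
D\big(A(\nabla p)\big)=\partial_t\rho\;\nu\otimes\nu+O\big(|\nabla p|^{q-1}|\nabla\nu|\big),\qquad \nu=\nabla p/|\nabla p|.
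\]
The first term is symmetric and nonnegative. The second is controlled by the dissipation of perimeter along the flow, which bounds $\iint|\nabla p|^{q-1}|\nabla\nu|^2\,dx\,dt$. This integral scales like an area, so its blow-ups vanish at $\cH^{n-1}$-almost every point.

At such a point, the flux integrated over \emph{any} time interval blows up to the gradient of a convex function. Integrating over the past shows that the limiting dry region is convex. Integrating over the future shows that each component of the limiting wet region is convex. Only a single planar front or a collision of two planar fronts can remain. In the first case we prove smoothness. In the second case the dissipation measure has $(n-1)$-density exactly $2$, which gives finite measure and rectifiability.

Three further estimates are needed, all without the obstacle problem. The bound \eqref{eq:loglip} comes from a Bernstein argument. The optimal growth of the integrated flux comes from Wolff potentials. Finally, the improvement of flatness must allow the pressure to jump in time, since a distant collision is felt instantly.

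\subsection{Literature review}
Power-law Hele-Shaw flow was studied by Aronsson--Janfalk \cite{AJ}. Formal results and conjectures appear in King--McCue \cite{KMc} and Richardson--King \cite{RK}. Weak solutions of Hele-Shaw problems with Leray--Lions operators in bounded containers are well understood; see Andreu--Igbida--Maz\'on--Toledo \cite{AIMT}. The new part of Theorem~\ref{thm:gwp} is the estimate \eqref{eq:loglip}. The test function in our comparison principle goes back to Blanchard--Porretta \cite{BP}.

Graph solutions of nonlinear Hele-Shaw type problems are treated in \cite{CGS,AS}. For $q=2$, flat fronts were shown to be $C^{1,\alpha}$ by Chang-Lara--Guillen \cite{CG}. Section~\ref{sec:flat} follows the linearization strategy of \cite{DeS,CG,DFS} and uses the hodograph transform of \cite{KN}. Our dissipation is the defect in Kato's inequality, which underlies the classical $BV$ estimate for nonlinear diffusion. It is a relative of the curvature term of Sternberg--Zumbrun \cite{SZ}.

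\subsection{Outline of the paper}
\begin{enumerate}
\item Section~\ref{sec:notation} fixes notation, and Section~\ref{sec:weak} defines weak solutions and proves the comparison principle.
\item Section~\ref{sec:reg} introduces a regularized equation and proves the two main a priori estimates.
\item Section~\ref{sec:gwp} passes to the limit, proves Theorem~\ref{thm:gwp}, and establishes growth and nondegeneracy.
\item Section~\ref{sec:flat} shows that flat fronts are smooth.
\item Section~\ref{sec:blowup} classifies blow-ups and proves Theorem~\ref{thm:main} and Corollary~\ref{cor:plane}. The classical results we use are stated in Appendix~\ref{sec:appendix}.
\end{enumerate}

\section{Notations and Conventions}\label{sec:notation}
We write $\Delta_qp=\Div A(\nabla p)$, $p(t)=p(\cdot,t)$ and $x=(x',x_n)$. The radial function $\Phi$ solves $-\Delta_q\Phi=\delta_0$, and $\Phi(r)$ is its value on $\partial B_r$. Thus $|\Phi'(r)|^{q-1}=1/\cH^{n-1}(\partial B_r)$, and $\Phi$ is unbounded near the origin exactly when $q\le n$.

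Functions in $W^{1,q}$ are identified with their quasicontinuous representatives, and suprema are essential suprema. A \emph{slab} is the closed region between two distinct parallel hyperplanes. Constants $c,C>0$ depend only on $n$ and $q$ unless stated otherwise.

\section{Weak Solutions and the Comparison Principle}\label{sec:weak}

\begin{definition}[Local solution]\label{def:local}
Let $D\subset\R^n$ be open and let $I$ be an open interval. A local solution in $D\times I$ consists of a continuous $T:D\to\R$ and a locally bounded Borel function $p\geq0$ with the following properties.
\begin{enumerate}[(i)]
\item For every $t\in I$, the function $p(t)\in W^{1,q}_\loc(D)$ is positive and $q$-harmonic in $\{T<t\}$, and it vanishes on $\{T\ge t\}$.
\item The measures $\mu_t:=\Delta_qp(t)$ satisfy $\int_s^t\mu_\tau\,d\tau=\chi_{\{s\le T<t\}}\,dx$ for all $s<t$ in $I$.
\end{enumerate}
\end{definition}

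Testing the equation in (i) with $\min\{\varphi,p/\kappa\}$, where $\varphi\ge0$ and $\kappa\downarrow0$, shows that $\mu_t$ is a nonnegative measure. It is supported in $\{T=t\}$ and does not charge sets of zero $q$-capacity. By (ii), the sets $\{T=t\}$ with $t\in I$ are Lebesgue null.

Local solutions are preserved by rigid motions and by the scaling $p(rx,rt)/r$. They are also preserved by a \emph{change of clock}. Given a Borel function $\lambda(t)$ bounded between two positive constants, and a primitive $\tau$ of $\lambda^{q-1}$, this is the transformation
\[
\tilde T=\tau\circ T,\qquad \tilde p(x,\tau(t))=p(x,t)/\lambda(t).
\]

\begin{definition}[Weak solution]\label{def:weak}
A weak solution of \eqref{eq:HS} on $(0,t_*)$ is a local solution in $U\times(0,t_*)$ with $T>0$ that extends across $\overline{\Omega_0}$ as follows. For almost every $t$, $p(t)$ is a nonnegative function in $W^{1,q}_\loc(\R^n\setminus\{0\})$ with bounded support, and $\Delta_qp(t)=\mu_t$ in $\R^n\setminus\{0\}$, where $\mu_t$ is extended by zero outside $U$. Near the origin we require that $p(t)-\Phi$ be bounded if $q\le n$, and that $p(t)\in W^{1,q}$ with $-\Delta_qp(t)=\delta_0$ if $q>n$.
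\end{definition}

For $\Omega_0=B_a$ we have the radial solution
\begin{equation}\label{eq:radial}
p=\big(\Phi-\Phi(\varrho(t))\big)_+,\qquad |B_{\varrho(t)}|=|B_a|+t.
\end{equation}
The next lemma allows moving domains and barriers that are only measurable in time.

\begin{lemma}[Comparison principle]\label{lem:cp}
Let $D$ be open, let $T_1,T_2:D\to\R$ be continuous, and suppose that $\{T_1<t_0\}\subset\{T_2<t_0\}$. For almost every $t\in(t_0,t_1)$, let $D_t\subset\R^n$ be open, let $p_1,p_2\in W^{1,q}_\loc(D_t)$ be nonnegative and locally bounded, and let $\mu_{1,t},\mu_{2,t}\ge0$ be Radon measures on $D_t$ such that:
\begin{enumerate}[(a)]
\item $p_i=0$ on $D_t\cap\{T_i\ge t\}$, and $\mu_{i,t}$ is carried by $\{T_i=t\}$ and does not charge sets of zero capacity;
\item $\Delta_qp_1-\Delta_qp_2\ge\mu_{1,t}-\mu_{2,t}$ in $D_t$;
\item $(p_1-p_2)_+$ has compact support in $D_t$.
\end{enumerate}
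Assume that $\int_{t_0}^t\mu_{i,s}\,ds=\chi_{\{t_0\le T_i<t\}}dx$ and that this measure is finite for $t<t_1$. Then $\{T_1<t\}\subset\{T_2<t\}$ for $t_0\le t\le t_1$. Moreover, $p_1\le p_2$ at every time at which (a)--(c) hold.
\end{lemma}

\begin{proof}
Let $E=\{T_1<T_2\}$. Fix a time at which (a)--(c) hold, and take $\theta\in C_c^\infty(E\cap D_t)$ with $0\le\theta\le1$. We test (b) with
\[
\psi=\min\big\{1,\big(\theta+(p_1-p_2)/\kappa\big)_+\big\}.
\]
On $E\cap\{T_1=t\}$ both pressures vanish, so $\psi=\theta$. On $\{T_2=t\}\setminus E$ both pressures and $\theta$ vanish, so $\psi=0$. The monotonicity of $A$ gives
\[
\int\theta\,d\mu_{1,t}-\mu_{2,t}(E)\le\int_{\{|p_1-p_2|\le\kappa\}}|A(\nabla p_1)-A(\nabla p_2)|\,|\nabla\theta|\,dx .
\]
The right side tends to zero with $\kappa$. Letting $\theta\uparrow\chi_{E\cap D_t}$, we get $\mu_{1,t}(E)\le\mu_{2,t}(E)$, and integration in time yields
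\[
|E\cap\{t_0\le T_1<t\}|\le|E\cap\{t_0\le T_2<t\}|.
\]
The set on the right is contained in the set on the left, and their difference contains the open set $\{T_1<t<T_2\}$. This open set is therefore empty for every $t\in(t_0,t_1)$, which proves the inclusion. Consequently $(p_1-p_2)_+$ vanishes on $\{T_2=t\}$. Testing (b) with it gives $p_1\le p_2$.
\end{proof}

\begin{corollary}[Uniqueness]\label{cor:unique}
If two weak solutions start from $\Omega_0^1\subset\Omega_0^2$, then $\{T_1<t\}\setminus\overline{\Omega_0^2}\subset\{T_2<t\}$, and $p_1(t)\le p_2(t)$ for almost every $t$.
\end{corollary}

\begin{proof}
Take $D=\R^n\setminus\overline{\Omega^2_0}$ and restrict $\mu_{1,t}$ to $D$. If $q>n$, apply the lemma with $D_t=\R^n$; the Dirac masses cancel in (b). If $q\le n$, take $D_t=\R^n\setminus\{0\}$ and replace $p_2$ by $\lambda p_2(x,\lambda^{q-1}t)$ with $\lambda>1$, so that (c) holds. Letting $\lambda\downarrow1$ gives the inclusion. The last step of the lemma then gives $p_1(t)\le\lambda p_2(t)$ for all $\lambda>1$.
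\end{proof}

\section{Parabolic Regularization}\label{sec:reg}

\subsection{The regularized equation}
Fix a smooth function $\beta$ with values between $1$ and $q-1$, equal to $q-1$ on $[-1,1]$ and to $1$ outside $[-2,2]$. For small $\eps>0$ define
\[
\frac{sG_\eps'(s)}{G_\eps(s)}=\beta(\eps\log s),\quad G_\eps(1)=1,\qquad A_\eps(\xi)=G_\eps(|\xi|)\frac{\xi}{|\xi|},\qquad b_\eps(s)=\frac{s}{s+\eps}.
\]
Then $G_\eps(s)=s^{q-1}$ for $|\log s|\le1/\eps$, and $G_\eps$ is linear near $0$ and near $\infty$. Also $|sb_\eps''|\le2b_\eps'$.

Fix $R$ with $\Omega_0\subset B_{R/4}$, a standard radial mollifier $f_\eps$ supported in $B_\eps$, and smooth domains $\Omega_0^\eps\Subset\Omega_0$ exhausting $\Omega_0$. Let $\Phi_\eps$ and $p^0_\eps$ solve $-\Div A_\eps(\nabla v)=f_\eps$ with zero boundary values in $B_R$ and in $\Omega^\eps_0$, respectively. Extend $p_\eps^0$ by zero.

We have $\Phi_\eps=\Phi-\Phi(R)$ outside $B_\eps$, and $\Phi_\eps$ is uniformly bounded if $q>n$. If $B_{r}\Subset\Omega_0$, comparison gives $p_\eps^0\ge\Phi_\eps-\Phi_\eps(r)$ in $B_r$. In nondivergence form the homogeneous equation is elliptic uniformly in $\eps$. Hence Harnack's inequality gives a uniform positive lower bound for $p^0_\eps$ on compact subsets of $\Omega_0$, and $b_\eps(p^0_\eps)\to\chi_{\Omega_0}$.

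We solve
\begin{equation}\label{eq:reg}
\partial_t\rho_\eps=\Div A_\eps(\nabla p_\eps)+f_\eps,\qquad\rho_\eps=b_\eps(p_\eps)\qquad\text{in }B_R\times(0,\infty),
\end{equation}
with zero lateral values and $p_\eps(0)=p_\eps^0$. For fixed $\eps$ this equation is uniformly parabolic on bounded ranges of $p_\eps\geq0$. By \cite[Chapter V]{LSU} it has a continuous solution that is smooth for $t>0$. The solution is smooth up to $t=0$ in $U\cap B_R$, where the datum vanishes.

Since $p^0_\eps$ is a stationary subsolution and $\Phi_\eps$ is a stationary solution, we have
\begin{equation}\label{eq:basic}
p^0_\eps\le p_\eps\le\Phi_\eps,\qquad\partial_tp_\eps\ge0,\qquad\int\partial_t\rho_\eps\,dx\le1,\qquad\int_{\{p_\eps<k\}}A_\eps(\nabla p_\eps)\cdot\nabla p_\eps\,dx\le k.
\end{equation}
The last two bounds hold at each time. They follow by integrating \eqref{eq:reg} and by testing it with $\min\{p_\eps,k\}$.

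\subsection{Structure of the flux}
In the rest of this section we work in $U\cap B_R$ and mostly omit $\eps$. Put
\[
g=|\nabla p|,\qquad\nu=\nabla p/g,\qquad G=G_\eps(g),\qquad a=DA_\eps(\nabla p)=\frac Gg\big(I+(\beta-1)\nu\otimes\nu\big).
\]
The linearized operator $\cL v=\partial_t(b'(p)v)-\Div(a\nabla v)$ annihilates $p_t$ and the components of $\nabla p$. If $\Psi$ is positively $1$-homogeneous and smooth near the values of $v=(v^k)$, then
\begin{equation}\label{eq:chain}
\cL\Psi(v)=\Psi_k\,\cL v^k-\Psi_{kl}\;a\nabla v^k\cdot\nabla v^l.
\end{equation}
In particular, where $g>0$,
\begin{equation}\label{eq:Lg}
\cL g=-g\sum_ka\nabla\nu_k\cdot\nabla\nu_k\le-cG|\nabla\nu|^2.
\end{equation}

\begin{lemma}\label{lem:flux}
Where $g>0$ we have, up to errors bounded by $CG|\nabla\nu|$,
\begin{equation}\label{eq:flux}
D\big(A_\eps(\nabla p)\big)\approx\rho_t\,\nu\otimes\nu,\qquad\nabla G\approx\rho_t\,\nu,\qquad a\nabla g\approx\rho_t\,\nu.
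\end{equation}
Consequently
\begin{equation}\label{eq:hess}
|D^2p|\le Cg\big(|\nabla\nu|+\rho_t/G\big).
\end{equation}
\end{lemma}

\begin{proof}
The symmetry of $D^2p$ gives $\nabla g=\partial_\nu(g\nu)=(\partial_\nu g)\nu+g\,\partial_\nu\nu$. The equation reads $\rho_t=G_\eps'(g)\partial_\nu g+G\Div\nu$. These two identities give the last two relations in \eqref{eq:flux}. The first follows from $A_\eps(\nabla p)=G\nu$. Its left side equals $aD^2p$, which gives \eqref{eq:hess}.
\end{proof}

On $\{g=0\}$ we have $D^2p=0$ and $\rho_t=0$ almost everywhere. We set $\nu=0$ and $\nabla\nu=0$ there, so that \eqref{eq:flux} holds almost everywhere.

\subsection{A lower bound for the speed}

\begin{proposition}\label{prop:speed}
If $\eps\le\eps_0(n,q)$ and $B_r(x_0)\Subset U\cap B_R$, then $r|\nabla p|\le C(tp_t+p)$ at $x_0$ for all $t>0$.
\end{proposition}

\begin{proof}
The scaling $p(x_0+rx,rt)/r$ preserves $A_\eps$ and the inequality $|sb''|\le2b'$, so we may assume that the ball is $B_1$. Fix $\zeta\in C_c^\infty(B_1)$ with $0\le\zeta\le1$ and $\zeta(0)=1$, and put $w=\zeta^2g$. Since $|\nabla a|\le CG|D^2p|/g^2$, \eqref{eq:Lg} and \eqref{eq:hess} give
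\[
\cL w\le-c\zeta^2G|\nabla\nu|^2+C\zeta\frac Gg|D^2p|+CG\le-\frac c2\zeta^2G|\nabla\nu|^2+C\rho_t+CG.
\]
Next, $a\nabla p=\beta A_\eps(\nabla p)$ and $|\nabla\beta|\le C\eps|D^2p|/g$. Hence
\[
|\cL p|=\big|(b'+pb'')p_t-\beta\rho_t-G\nu\cdot\nabla\beta\big|\le C\rho_t+C\eps G|\nabla\nu|.
\]
Let $M\geq1$ be a large constant. On the open set $\{w>Mp\}$ define
\[
s=Mp/w\in[0,1),\qquad Z=(w-Mp)^2/w,\qquad X=|\nabla\nu|+|\nabla s|,
\]
and extend $Z$ by zero. By \eqref{eq:chain},
\begin{equation}\label{eq:LZ}
\begin{aligned}
\cL Z&=(1-s^2)\cL w-2M(1-s)\cL p-2w\,a\nabla s\cdot\nabla s\\
&\le(1-s)\big[-c\zeta^2GX^2+CM\rho_t+CG+C\eps MGX\big].
\end{aligned}
\end{equation}
Differentiating $Mp=sw$ and using \eqref{eq:hess} gives $M\le C\zeta^2(X+\rho_t/G)+C$. For large $M$ the last constant can be absorbed. We multiply by $MG/\zeta^2$ and use Young's inequality to obtain
\[
M^2G/\zeta^2\le C\zeta^2GX^2+CM\rho_t.
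\]
It follows that
\[
G+\eps MGX\le(M^{-2}+\eps)\big(M^2G/\zeta^2+\zeta^2GX^2\big)\le C(M^{-2}+\eps)\big(\zeta^2GX^2+M\rho_t\big).
\]
Fix $M$ large and $\eps_0$ small. Then \eqref{eq:LZ} gives $\cL Z\le C_0\rho_t=\cL(C_0tp_t)$ in $\{Z>0\}$. The function $Z$ is continuous and vanishes on the parabolic boundary, and $p_t\ge0$. The maximum principle gives $Z\le C_0tp_t$. Since $w\le Z+2Mp$, the proposition follows.
\end{proof}

\subsection{Dissipation of perimeter}

\begin{proposition}\label{prop:diss}
The distribution $m_\eps:=-\cL g$ is a measure, and $m_\eps\ge cG|\nabla\nu|^2\,dx\,dt$. For $\zeta\in C_c^\infty(U\cap B_R)$,
\begin{equation}\label{eq:per}
\int\zeta\,|\nabla\rho(t)|\,dx+\int_{U\times[0,t]}\zeta\,dm_\eps=-\int_0^t\!\!\int a\nabla g\cdot\nabla\zeta\,dx\,ds.
\end{equation}
The measures $m_\eps$ are bounded on compact subsets of $(U\cap B_R)\times[0,\infty)$, uniformly in $\eps$.
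\end{proposition}

\begin{proof}
Apply \eqref{eq:chain} to the length of the vector $(\nabla p,\kappa)$, where $\kappa>0$ is constant. The first term on the right is $O(\kappa)$, and the second is nonpositive. Letting $\kappa\to0$, Fatou's lemma and \eqref{eq:Lg} give the first claim. Identity \eqref{eq:per} follows because $b'(p)g=|\nabla\rho|$ and $\rho(0)=0$ in $U$.

Now use \eqref{eq:per} with $\zeta^2$ in place of $\zeta$, where $0\le\zeta\le1$. By \eqref{eq:flux}, the bound $\int_0^t\rho_t\,ds\le1$ and Young's inequality,
\[
\int_{U\times[0,t]}\zeta^2\,dm_\eps\le C\int|\nabla\zeta|\,dx+C\int_0^t\!\!\int|\nabla\zeta|^2G\,dx\,ds.
\]
The right side is bounded by \eqref{eq:basic}, since $G\le1+gG$.
\end{proof}

\section{Global Well-Posedness and Estimates for the Flux}\label{sec:gwp}

\subsection{Proof of Theorem~\ref{thm:gwp}}
Uniqueness is Corollary~\ref{cor:unique}. For existence we let $\eps\to0$ in \eqref{eq:reg}.

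\emph{Step 1: compactness.} We work locally in $B_R\setminus\{0\}$, or in $B_R$ if $q>n$. By \eqref{eq:basic}, $\nabla p_\eps(t)$ and $A_\eps(\nabla p_\eps(t))$ are uniformly bounded in $L^\sigma_\loc$ for some $\sigma>1$. By monotonicity in time, along a subsequence $p_\eps(t)\to p(t)$ in $L^1_\loc$ and $\rho_\eps(t)\rightharpoonup\rho(t)$ for every $t$. Lower semicontinuity in \eqref{eq:basic} bounds $p(t)$ in $W^{1,q}_\loc$.

The gradients converge by the argument of Boccardo--Murat \cite{BM}. Fix $t$, a cutoff $\zeta\geq0$ and a smooth function $\varphi$. Test \eqref{eq:reg} with $\zeta$ times the truncation of $p_\eps-\varphi$ at the levels $\pm\kappa$. Since $\partial_t\rho_\eps$ and $f_\eps$ are bounded in $L^1$,
\[
\limsup_{\eps\to0}\int_{\{|p_\eps-\varphi|<\kappa\}}\zeta\,\big(A_\eps(\nabla p_\eps)-A_\eps(\nabla\varphi)\big)\cdot\nabla(p_\eps-\varphi)\le C_\zeta\kappa+\int\zeta|\nabla\varphi|^{q-1}|\nabla(p-\varphi)|.
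\]
Let $\varphi\to p(t)$ in $W^{1,q}_\loc$ and then $\kappa\to0$. Strict monotonicity of $A$ shows that $\nabla p_\eps(t)\to\nabla p(t)$ in measure. Hence $A_\eps(\nabla p_\eps)\to A(\nabla p)$ in $L^1_\loc$. Away from the origin we obtain
\begin{equation}\label{eq:limit}
\Delta_qp(t)\ge0,\qquad\rho(t)=\chi_{\Omega_0}+\int_0^t\Delta_qp(s)\,ds.
\end{equation}
If $q>n$, the same holds across the origin with $\Delta_qp+\delta_0$ in place of $\Delta_qp$. At the countably many jump times we redefine $p(t)$ as the left limit.

\emph{Step 2: the arrival time.} Let $d(x)=\dist(x,\Omega_0\cup\partial B_R)$. Proposition~\ref{prop:speed} says that $d\,|\nabla(tp_\eps)|\le Ct\,\partial_t(tp_\eps)$. Integrating along curves gives
\[
tp_\eps(x,t)\le t'p_\eps(y,t')\qquad\text{if }|x-y|\le d(x)/2\text{ and }t'\ge te^{C|x-y|/d(x)}.
\]
Define $T(x)=\inf\{t:x\in\supp p(t)\}\in[0,\infty]$ in $U\cap B_R$. The last inequality shows that
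\begin{equation}\label{eq:Tcone}
T(y)\le T(x)\,e^{C|x-y|/d(x)}\qquad\text{for }|x-y|\le d(x)/2.
\end{equation}
It also shows that $p_\eps(t)$ has a positive lower bound, uniform for small $\eps$, on compact subsets of $\{T<t\}$. Thus $\rho(t)=1$ on $\Omega_0\cup\{T<t\}$, while \eqref{eq:limit} gives $\rho(t)=0$ on $\{T>t\}$.

By \eqref{eq:basic}, $\int\rho(t)$ is $1$-Lipschitz in $t$. So the finite level sets of $T$ are null and $|\{T<t\}|\le t$. Combining this with \eqref{eq:Tcone}, we find $T\ge cd^n>0$. Now \eqref{eq:limit} becomes
\[
\int_s^t\Delta_qp(\tau)\,d\tau=\chi_{\{s\le T<t\}}\qquad\text{in }B_R\setminus\{0\}.
\]
Hence for almost every $t$ the measure $\Delta_qp(t)$ is carried by $U$ and vanishes in $\{T<t\}$. For every $t$, the function $p(t)$ is the increasing limit of such functions $p(s)$, $s<t$. These are bounded in $W^{1,q}_\loc$ and vanish near $\{T\ge t\}$. So Definition~\ref{def:local}(i) holds for every $t$. The condition at the origin follows from Step~1 if $q>n$, and from $\Phi_\eps-\Phi_\eps(r)\le p_\eps\le\Phi_\eps$ if $q\le n$.

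\emph{Step 3: removing the container.} On $\partial B_{R/2}$ we have $T\ge t_R:=cR^n$. Replace $T$ by $\min\{T,t_R\}$, and set $p=0$ and $T=t_R$ outside $B_{R/2}$. This gives a weak solution on $(0,t_R)$. By Corollary~\ref{cor:unique}, these solutions are consistent as $R\to\infty$. If $\Omega_0\subset B_{R_0}$, comparison with \eqref{eq:radial} gives
\begin{equation}\label{eq:sandwich}
\big(\Phi-\Phi(\varrho_1(t))\big)_+\le p(t)\le\big(\Phi-\Phi(\varrho_2(t))\big)_+,\qquad|B_{\varrho_1(t)}|=t,\quad|B_{\varrho_2(t)}|=t+|B_{R_0}|.
\end{equation}
In particular the resulting arrival time is finite. Estimate \eqref{eq:loglip} follows from \eqref{eq:Tcone}. \qed

\subsection{The dissipation measure}
For $0\le s\le t$ we define the integrated flux and the integrated speed by
\[
W_{s,t}=\int_s^tA(\nabla p)\,d\tau,\qquad S_{s,t}=\int_s^t|\nabla p|^{q-1}\,d\tau.
\]

\begin{proposition}\label{prop:m}
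Let $D\Subset U$ be open and $t_*>\sup_DT$. There are a finite measure $m\ge0$ on $D\times[0,t_*]$ and a function $0\le\omega\in L^1(D)$ with the following properties. Let $B\Subset D$ be a ball, let $0\le s\le t<t_*$, and put $\Lambda=(\int_B\omega)^{1/2}(\int_BS_{s,t})^{1/2}$.
\begin{enumerate}[(a)]
\item Up to measures of total variation at most $C\Lambda$ in $B$, the derivative $DW_{s,t}$ is a symmetric nonnegative matrix with trace $\chi_{\{s\le T<t\}}$, and $\nabla S_{s,t}$ is a vector of length at most $\chi_{\{s\le T<t\}}$.
\item If $s=0$, $t\ge\sup_BT$ and $\zeta\in C_c^\infty(B)$, then
\[
\Big|\int_{B\times[0,t]}\zeta\,dm-\int S_{0,t}\,\Delta\zeta\,dx\Big|\le C\Lambda\|\nabla\zeta\|_{L^\infty}.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Take $R$ large and let $m$ be a weak limit of $m_\eps$. Let $\bar m$ be its projection to $D$, and let $\omega$ be the density of the absolutely continuous part of $\bar m$. Choose an open set $O$ that carries the singular part. Cauchy--Schwarz, applied separately on $\overline B\setminus O$ and on $B\cap O$, gives
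\[
\limsup_{\eps\to0}\int_s^t\!\!\int_BG|\nabla\nu|\le C\Lambda+C\Big(\bar m(D)\int_{B\cap O}S_{s,t}\Big)^{1/2}.
\]
The last term can be dropped, since $|O|$ can be taken arbitrarily small. Integrating the first two relations of \eqref{eq:flux} in time and letting $\eps\to0$ proves (a).

For (b), replace $a\nabla g$ by $\nabla G$ in \eqref{eq:per}, using \eqref{eq:flux}, and integrate by parts. If $t>\sup_BT$, then $p_\eps(t)$ is uniformly positive in $B$. So $|\nabla\rho_\eps(t)|\le\eps|\nabla p_\eps|/p_\eps^2\to0$ in $L^1(B)$. This proves (b) for all but countably many $t>\sup_BT$. The remaining cases follow by continuity from the right.
\end{proof}

\subsection{Growth and nondegeneracy}

\begin{lemma}[Growth]\label{lem:growth}
Let $x_0$ range over a compact subset of $U$. There are $C_*,r_*>0$, depending on this set and on the solution, such that for $r\le r_*$
\[
\int_0^{T(x_0)}\sup_{B_r(x_0)}p(t)^{q-1}\,dt\le C_*r^q,\qquad\int_{B_r(x_0)}S_{0,T(x_0)}\,dx\le C_*r^{n+1}.
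\]
\end{lemma}

\begin{proof}
All balls are centered at $x_0$. For $t<T(x_0)$ put $M(r)=\sup_{B_r}p(t)$, and let $\cW(r)$ be the Wolff potential \eqref{eq:wolff} of $\mu_t$. We claim that for every $\kappa>0$,
\begin{equation}\label{eq:Mdecay}
M(r)\le\kappa M(4r)+C_\kappa\cW(4r).
\end{equation}
By homogeneity, it suffices to take $r=1$, $M(4)=1$, $M(1)>\kappa$, and to bound $\cW(4)$ from below.

Let $h$ be the $q$-harmonic function in $B_2$ with the boundary values of $p=p(t)$. Then $p\le h\le1$, and Harnack's inequality gives $h(x_0)\ge c\kappa$. Both functions have bounded energy in $B_2$, and
\[
\int_{B_2}\big(A(\nabla h)-A(\nabla p)\big)\cdot\nabla(h-p)\,dx=\int_{B_2}(h-p)\,d\mu_t\le C\cW(4)^{q-1}.
\]
Hence $\|h-p\|_{L^q(B_2)}=o(1)$ as $\cW(4)\to0$. For small $s$ we have $|h-h(x_0)|\le Cs$ in $B_{3s}$. Thus $v=h(x_0)+Cs-p$ is nonnegative and $q$-superharmonic there, and $\inf_{B_s}v\le2Cs+o(1)$. Since $p$ vanishes near $x_0$, Theorem~\ref{thm:KM} gives
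\[
c\kappa\le v(x_0)\le Cs+o(1).
\]
Choosing $s\ll\kappa$ shows that $\cW(4)$ cannot be too small. This proves \eqref{eq:Mdecay}.

With $r_j=2^{-j}r$, we have $\cW(r)^{q-1}\le C\sum_{j\ge0}2^jr_j^{q-n}\mu_t(B_{r_j})$. Since $\int\mu_t(B_{r_j})\,dt\le|B_{r_j}|$ and $q>1$, the time integral of the right side is at most $Cr^q$. So for small $\kappa$ the function $F(r)=\int_0^{T(x_0)}M(r)^{q-1}dt$ satisfies
\[
F(r)\le\tfrac124^{-q}F(4r)+Cr^q.
\]
Iteration proves the first estimate. The second follows from \eqref{eq:sub}.
\end{proof}

\begin{lemma}[Nondegeneracy]\label{lem:nondeg}
Let $B_r(x_0)\Subset U$ be contained in $K(s)$, where $s\ge0$. If $\int_s^t\sup_{B_r(x_0)}p^{q-1}\,d\tau\le cr^q$, then $B_{r/2}(x_0)\subset K(t)$. In particular, no point $x$ is interior to $K(T(x))$.
\end{lemma}

\begin{proof}
Rescale the ball to $B_1$. Put $\lambda(\tau)=C(\sup_{B_1}p(\tau)+\kappa)$ with $\kappa>0$, and consider the closing hole
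\[
Q=\lambda(\tau)\big(\Phi(\varrho(\tau))-\Phi\big)_+,\qquad|B_{\varrho(\tau)}|=|B_{3/4}|-\int_s^\tau\lambda^{q-1}.
\]
This is a local solution, and $Q\ge p$ for $7/8\le|x|<1$ if $C$ is large. If $c$ and $\kappa$ are small, then $\varrho(t)>1/2$. Lemma~\ref{lem:cp} gives the first claim. The second follows because $p$ is locally bounded.
\end{proof}

\section{Regularity of Flat Fronts}\label{sec:flat}

\begin{definition}
A local solution is \emph{$\eta$-flat} in $B_r(x_0)$ if, for some unit vector $e$ and after a change of clock,
\begin{equation}\label{eq:flat}
\big((x-x_0)\cdot e+t-\eta r\big)_+\le p(x,t)\le\big((x-x_0)\cdot e+t+\eta r\big)_+\quad\text{in }B_r(x_0)\times(-r/2,r/2).
\end{equation}
\end{definition}

\begin{proposition}[Flat fronts are smooth]\label{prop:flat}
There is $\eta_0(n,q)>0$ such that, if a local solution is $\eta_0$-flat in $B_r(x_0)$, then $x_0$ is regular.
\end{proposition}

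The main step is the following lemma. We compare with the linearized problem in a long, thin cylinder moving with the front. There the initial and lateral data have exponentially small influence, so no Harnack inequality up to the front is needed.

\begin{lemma}[Improvement of flatness]\label{lem:improve}
There are $\vartheta\in(0,1/4)$ and $\eta_1>0$ with the following property. If \eqref{eq:flat} holds with $\eta\le\eta_1$, then the solution is $\eta/2$-flat in $B_{\vartheta r}(x_0)$. The new direction $e'$ and the factor $\lambda$ of the new clock satisfy $|e'-e|+|\lambda-1|\le C\eta$.
\end{lemma}

\begin{proof}
Let $L$ be a large constant. We may assume $x_0=0$, $e=e_n$ and $r=4L$. Put $\delta=4L\eta$ and $y=x_n+t$. Throughout, $|t|\le L$ and $\delta$ is small depending on $L$.

\emph{Step 1: the linear problem.} Where $p>0$, the function $v=(p-y)/\delta$ satisfies $|v|\le1$. In $\{|x'|<L+2,\ |y-1|<1/2\}$, interior estimates show that $\nabla p$ is close to $e_n$, and then that every spatial derivative of $v$ is bounded. Let $\gamma(x',t)$ be $v|_{y=1}$ times a cutoff that equals $1$ for $|x'|\le L$ and $0$ for $|x'|\ge L+1$.

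With $\cL_0=\Delta_{x'}+(q-1)\partial_y^2$, we solve
\[
\cL_0w=0\ \text{ in }\{0<y<1\},\qquad w=\gamma\ \text{ on }\{y=1\},\qquad\partial_tw=(q-1)\partial_yw\ \text{ on }\{y=0\},
\]
where the trace $\phi=w|_{y=0}$ vanishes at $t=-L$. After a Fourier transform in $x'$, this is the ordinary differential equation
\[
\partial_t\hat\phi=(q-1)\frac{k}{\sinh k}\big(\hat\gamma-\hat\phi\cosh k\big),\qquad k=\frac{|\xi|}{\sqrt{q-1}}.
\]
The maximum principle gives $|w|\le1$ and bounds every tangential derivative of $w$. The equation then bounds all spatial derivatives, independently of $L$. So $\phi$ and $\nabla\phi$ are Lipschitz in time. We use $(q-1)\partial_yw$ as the value of $\partial_t\phi$ at every time.

\emph{Step 2: barriers.} For a small constant $c_0>0$, the function
\[
\psi=2(4-y-y^2)\Big(e^{-c_0(t+L)}+e^{c_0(\sqrt{1+|x'|^2}-L)}\Big)
\]
satisfies $\cL_0\psi\le-c\psi$ for $0\le y\le1$, and $\partial_t\psi-(q-1)\partial_y\psi\ge c\psi$ on $\{y=0\}$. Also $\psi\ge3$ if $t=-L$ or $|x'|\ge L-1$. Put
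\[
w^\pm=w\pm\psi,\qquad\phi^\pm=w^\pm|_{y=0},\qquad z^\pm=y+\delta\phi^\pm(x',t).
\]
In $D_t^\pm=\{|x'|<L,\ |z^\pm|<1\}$ define
\[
Q^\pm=y+\delta w^\pm(x',z^\pm,t)\ \text{ if }z^\pm>0,\qquad Q^\pm=0\ \text{ if }z^\pm\le0.
\]
Then $Q^\pm$ is continuous in $x$ and positive exactly where $z^\pm>0$. In that region,
\[
\Delta_qQ^\pm=\pm\delta\cL_0\psi+O(\delta^2).
\]
The front $\{z^\pm=0\}$ has speed $V^\pm=1+\delta\partial_t\phi^\pm+O(\delta^2)$, and on it
\[
V^\pm-|\nabla Q^\pm|^{q-1}=\pm\delta\big(\partial_t\psi-(q-1)\partial_y\psi\big)+O(\delta^2).
\]
Let $\mu_t^\pm$ be $V^\pm$ times the surface measure of this front. For small $\delta$ we obtain $\Delta_qQ^+\le\mu^+_t$ and $\Delta_qQ^-\ge\mu_t^-$.

We check the ordering near $\partial D_t^\pm$. Near $z^\pm=1$ we have $\pm(Q^\pm-p)=\delta\psi+O(\delta^2+\delta|1-z^\pm|)>0$. Near $z^\pm=-1$ both $Q^\pm$ and $p$ vanish. If $|x'|\ge L-1$ or $t=-L$, then $\pm w^\pm\ge2$, and \eqref{eq:flat} gives $Q^-\le p\le Q^+$. Lemma~\ref{lem:cp}, with $D=\{|x'|<L,\ |x_n|<L+1\}$, now gives $p\le Q^+$ in $D_t^+$ and $Q^-\le p$ in $D_t^-$, for every $|t|<L$.

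\emph{Step 3: expansion.} Let $e'$ be the unit vector in the direction of $(\delta\nabla\phi(0,0),1)$, and set
\[
\lambda(t)=1+\delta\,\partial_yw(0,0,t),\qquad\tau(t)=\delta\phi(0,0)+\int_0^t\lambda^{q-1}.
\]
Let $|x|,|t|\le\sigma:=L^{-2}$. The boundary condition for $w$ gives $\tau(t)=t+\delta\phi(0,t)+O(\delta^2)$. With $\mathcal E=\delta(\sigma^2+e^{-c_0L}+\delta)$, Taylor's formula yields
\[
z^\pm=x\cdot e'+\tau(t)+O(\mathcal E),\qquad Q^\pm=\lambda(t)z^\pm+O(\mathcal E)\quad\text{where }z^\pm>0.
\]
Therefore
\[
(x\cdot e'+\tau-C\mathcal E)_+\le p/\lambda\le(x\cdot e'+\tau+C\mathcal E)_+,
\]
with $C$ independent of $L$. Choose $L$ large and then $\eta_1$ small, so that $C\mathcal E\le\delta\sigma/(8L)=\eta\sigma/2$. This proves the lemma with $\vartheta=\sigma/(4L)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:flat}]
Regularity is unaffected by a change of clock, so we assume \eqref{eq:flat} with $x_0=0$, $r=1$, $e=e_n$ and $\eta=\eta_0$. For $x_1\in B_{1/8}$ the solution is $2\eta_0$-flat in $B_{1/2}(x_1)$. By Lemma~\ref{lem:improve} it is $2^{1-j}\eta_0$-flat in the ball of radius $\vartheta^j/2$ about $x_1$, for every $j$. The directions and the products of the clock factors converge geometrically.

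We evaluate these inequalities at the time $T(x_1)$, when the $j$th clock is within $2^{-j}\vartheta^j\eta_0$ of zero. With $\vartheta^\alpha=1/2$, we obtain a vector $\xi=\xi(x_1)$ such that $|\xi-e_n|\le C\eta_0$ and $p(x,T(x_1))$ lies between the two functions
\[
\big(\xi\cdot(x-x_1)\pm C\eta_0|x-x_1|^{1+\alpha}\big)_+.
\]
So near the origin, and for small $|t|$, the fronts are $C^{1,\alpha}$ graphs. Interior estimates in balls tangent to the front give $\|\nabla p(t)-e_n\|_{C^\alpha}\le C\eta_0$ in the wet region, up to its boundary.

Define the hodograph function $v$ by $p(x',s-t+v(x',s,t),t)=s$ for $s\ge0$, where $s=0$ corresponds to the front. Its $C^{1,\alpha}$ norm in $(x',s)$ is at most $C\eta_0$ at each time. In these variables Definition~\ref{def:local} becomes
\begin{equation}\label{eq:hodo}
\Div\mathcal B(\nabla v)=0\ \text{ in }\{s>0\},\qquad\partial_tv=\mathcal B(\nabla v)\cdot e_n\ \text{ on }\{s=0\},
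\end{equation}
where
\[
\mathcal B(\xi)=\Big(\frac{(1+|\xi'|^2)^{(q-2)/2}}{(1+\xi_n)^{q-2}}\,\xi',\ \ 1-\frac{(1+|\xi'|^2)^{q/2}}{(1+\xi_n)^{q-1}}\Big),\qquad D\mathcal B(0)=\operatorname{diag}(1,\dots,1,q-1).
\]
For small $\eta_0$, Lemma~\ref{lem:schauder} applies to the tangential difference quotients of $v$. Recovering $\partial_s^2v$ from the equation, we obtain a $C^{2,\alpha}$ bound that is uniform in time.

Suppose that $v$ is bounded in $C^{k+1,\alpha}$ with $k\ge1$. Then the tangential difference quotients of its tangential derivatives of order $k$ solve the same linear problem, with a forcing $F$ bounded in $C^\alpha$. This gives a $C^{k+2,\alpha}$ bound. By induction all spatial derivatives of $v$ are bounded in a fixed smaller cylinder. By \eqref{eq:hodo}, the tangential derivatives of $v|_{s=0}$ are Lipschitz in time. Thus the origin is regular.
\end{proof}

\section{Blow-Up Analysis and the Singular Set}\label{sec:blowup}
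Fix an open set $D\Subset U$, and let $m$ and $\omega$ be as in Proposition~\ref{prop:m}. Let $m_1$ be the restriction of $m$ to $\{t>T(x)\}$, and let $m_0$ be the projection of $m-m_1$ to $D$. Let $N$ be the set of points $x\in D$ at which the condition
\begin{equation}\label{eq:good}
\int_{B_r(x)}\omega+m_1\big(B_r(x)\times(T(x)-r,T(x)+r)\big)=o(r^{n-1})\qquad\text{as }r\to0
\end{equation}
fails. The first term is $O(r^n)$ outside a Lebesgue null set, and $m_1$ does not charge the graph of $T$. So Theorem~\ref{thm:gmt}(a) gives $\cH^{n-1}(N)=0$.

In Sections~\ref{ss:class}--\ref{ss:coll} we fix a point of $D\setminus N$ and translate it to the origin.

\subsection{Classification of blow-ups}\label{ss:class}
Let $r_k\to0$. We call a sequence of times $t_k$ \emph{admissible} if $\dist(0,K(t_k))=O(r_k)$. For such a sequence put
\[
K_k=K(t_k)/r_k,\qquad W_k(y)=W_{0,t_k}(r_ky)/r_k,\qquad S_k(y)=S_{0,t_k}(r_ky)/r_k.
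\]

\begin{proposition}\label{prop:blowup}
Along a subsequence, $W_k\to\nabla u$, $S_k\to S$ and $\chi_{K_k}\to\chi_K$ in $L^1_\loc(\R^n)$, and the following hold.
\begin{enumerate}[(a)]
\item $u$ is convex and $C^{1,1}$, $K=\{\nabla u=0\}$, and $\Delta u=1-\chi_K$. The function $S$ is $1$-Lipschitz and $S\ge|\nabla u|$.
\item Every limit $y$ of points $y_k\in K_k$ satisfies $S(y)=0$, and so lies in $K$. Every compact subset of the interior of $K$ lies in $K_k$ for large $k$.
\item If $t_k'\ge t_k$ is another admissible sequence, with limits $u'$ and $S'$, then $u'-u$ is convex and $|\nabla(S'-S)|\le\chi_K$.
\item Either $|K|=0$, or $K$ is a slab, a half-space or $\R^n$.
\end{enumerate}
\end{proposition}

\begin{proof}
Apply Lemma~\ref{lem:growth} at a point of $K(t_k)$ at distance $O(r_k)$ from the origin. It shows that $S_k\ge|W_k|$ is bounded in $L^1_\loc$. By \eqref{eq:good}, the quantity $\Lambda$ of Proposition~\ref{prop:m} for the ball $B_{Rr_k}$ is $o(r_k^n)$, for each fixed $R$. After rescaling, the errors in Proposition~\ref{prop:m}(a) therefore tend to zero.

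Hence $W_k$ and $S_k$ are bounded in $BV_\loc$, and a subsequence converges. The limit $S$ is $1$-Lipschitz. The derivative of the limit of $W_k$ is symmetric and nonnegative, with trace $1-\chi$, where $\chi$ is the weak limit of $\chi_{K_k}$. So this limit is $\nabla u$ with $u$ convex and $C^{1,1}$.

Let $K=\{\nabla u=0\}$, a closed convex set. Since $W_k=0$ almost everywhere on $K_k$, we have $\chi=0$ outside $K$. Since $\Delta u=0$ almost everywhere on $K$, we have $\chi=1$ there. Thus $\chi=\chi_K$ and the convergence is strong. This proves (a). The same argument for the time interval $(t_k,t_k')$ proves (c).

If $y_k\in K_k$ and $y_k\to y$, Lemma~\ref{lem:growth} gives $\int_{B_s(y)}S\le C_*s^{n+1}$ for all $s$. Hence $S(y)=0$. Next suppose that $B_{2s}(y)\subset K$, so that $|B_{2s}(y)\setminus K_k|\to0$. By \eqref{eq:sub} and Lemma~\ref{lem:growth},
\[
\int_0^{t_k}\sup_{r_kB_s(y)}p^{q-1}\,dt\le o(1)\int_0^{t_k}\sup_{r_kB_{2s}(y)}p^{q-1}\,dt=o(r_k^q).
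\]
Lemma~\ref{lem:nondeg} gives $B_{s/2}(y)\subset K_k$ for large $k$. This proves (b).

For (d), assume that $K$ has interior points. Let $R$ be large and take $t_k'=\sup_{B_{Rr_k}}T$. This sequence is admissible, and $t_k'\ge t_k$. The function $v=u'-u$ is convex, and $\Delta v=\chi_K$ in $B_R$. So on a component $O$ of $B_R\setminus K$ we have $D^2v=0$, and $\nabla v$ equals a constant $\xi$.

Let $F\supset O$ be the interior of the convex set $B_R\cap\{\nabla v=\xi\}$. Since $\Delta v=0$ in $F$, we have $|F\cap K|=0$. As $K$ is the closure of its interior, $F\cap K=\emptyset$. Therefore $O=F$ is convex.

Letting $R\to\infty$, we find that every component of $\R^n\setminus K$ is convex. Such a component is separated from $K$ by a hyperplane, so it is an open half-space. There can be at most two disjoint half-spaces, which proves (d).
\end{proof}

If $t_k=T(x_k)$ and $x_k/r_k\to\bar x$, then (b) and the last assertion of Lemma~\ref{lem:nondeg} show that $\bar x\in\partial K$. We set
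\[
\theta(x,r)=|K(T(x))\cap B_r(x)|/|B_r|.
\]
This is a continuous function of $(x,r)$, because $T$ is continuous and has null level sets.

\subsection{Points of positive density}

\begin{proposition}\label{prop:regular}
If $\limsup_{r\to0}\theta(0,r)>0$, then the origin is regular.
\end{proposition}

\begin{proof}
\emph{Step 1: all blow-ups are half-spaces.} We claim that $\theta(x_k,r_k)\to1/2$ whenever $r_k\to0$ and $|x_k|=O(r_k)$. By convexity of the blow-ups, every limit is at most $1/2$. By hypothesis, some blow-up of $K(T(0))$ is a slab or a half-space with the origin on its boundary. So there are radii $\varrho_k\to0$ with $\theta(0,\varrho_k)\to1/2$.

Suppose that $\theta(x_k,r_k)<\ell<1/2$ for all $k$. Passing to a subsequence of $(x_k,r_k)$, we can arrange that $r_k<\varrho_k$ and $\theta(x_k,\varrho_k)\to1/2$. Let $s_k\in(r_k,\varrho_k)$ be the largest radius with $\theta(x_k,s_k)=\ell$. Then $\liminf\varrho_k/s_k>1$.

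Blow up $K(T(x_k))$ at the scale $s_k$. The limit is a slab that occupies the fraction $\ell$ of the unit ball about its boundary point $\lim x_k/s_k$. It occupies a strictly smaller fraction of every larger concentric ball. This contradicts the choice of $s_k$ and proves the claim.

Applying the claim with the radii $Rr_k$, we see that every blow-up of $K(T(x_k))$ is a half-space with $\lim x_k/r_k$ on its boundary. The sets $K(t)$ are nested, so along a common subsequence these half-spaces all have the same outer normal. By Proposition~\ref{prop:blowup}(b), there are unit vectors $e_r$ and numbers $\eta_r\to0$ such that
\begin{equation}\label{eq:geoflat}
T(y)<T(x)\qquad\text{whenever }x,y\in B_r\text{ and }(y-x)\cdot e_r\ge\eta_rr.
\end{equation}

\emph{Step 2: a Carleson estimate.} Fix a small $\kappa>0$, and choose $r_0$ with $\eta_r\le\kappa$ for $r\le r_0$. Let $t=T(x)$ and $r=2^{-j}r_0\ge|x|/\kappa$. Put $M(r)=\sup_{B_r}p(t)$ and $H(r)=p(re_r/2,t)$.

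By \eqref{eq:geoflat}, inside $B_r$ the set $\Omega(t)$ contains $\{y\cdot e_r>2\kappa r\}$ and is contained in $\{y\cdot e_r>-2\kappa r\}$. Also $|e_r-e_{r/2}|\le C\kappa$. Harnack's inequality gives $H(r)\le CH(r/2)$, with $C$ independent of $\kappa$. It also gives $p\le C_\kappa H(r)$ in $B_{3r/4}\cap\{y\cdot e_r>3\kappa r\}$. So in $B_{3r/4}$ the function $(p-C_\kappa H(r))_+$ is supported in a strip of width $5\kappa r$. Applying \eqref{eq:sub} to it, we obtain
\[
\frac{M(r/2)}{H(r/2)}\le CC_\kappa+C\kappa^{1/q}\frac{M(r)}{H(r)}.
\]
Fix $\kappa$ with $C\kappa^{1/q}\le1/2$. At $r=r_0$ the ratio is bounded independently of $x$, because $p$ is nondecreasing in time and $T(r_0e_{r_0}/2)<\min_{|x|\le\kappa r_0}T$. Iteration gives
\begin{equation}\label{eq:carleson}
M(r)\le C'H(r),
\end{equation}
with $C'$ independent of $x$ and $r$.

\emph{Step 3: the pressure is almost linear.} Choose radii $r_k\to0$ of the form $2^{-j}r_0$, and coordinates such that $e_{r_k}\to e_n$. For $t\in I_k=[T(r_ke_n),T(-r_ke_n)]$, let $\tau_k(t)$ be the smallest $\tau\in[-1,1]$ with $T(-\tau r_ke_n)=t$. This function increases from $-1$ to $1-o(1)$. Define
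\[
P_k(y,t)=\frac{p(r_ky,t)}{r_k\lambda_k(t)},\qquad\text{with }\lambda_k(t)\text{ chosen so that }P_k(2e_n,t)=2+\tau_k(t).
\]
For each large $k$, $\lambda_k$ is bounded between positive constants. We claim that, uniformly in $t\in I_k$,
\begin{equation}\label{eq:linear}
P_k-(y_n+\tau_k)_+\to0\ \text{ in }L^\infty_\loc,\qquad A(\nabla P_k)-\chi_{\{y_n+\tau_k>0\}}e_n\to0\ \text{ in }L^1_\loc.
\end{equation}
Take $t_k\in I_k$ with $\tau_k(t_k)\to\tau$. By Step 1 the rescaled wet regions converge to $\{y_n+\tau>0\}$, in the sense of Proposition~\ref{prop:blowup}(b). By \eqref{eq:carleson} and Harnack's inequality, the functions $P_k(t_k)$ are locally bounded. Comparison with radial $q$-harmonic functions about exterior balls shows that they are uniformly small near the limiting hyperplane.

A subsequence thus converges locally uniformly to a continuous function $P$, which is positive and $q$-harmonic in the half-space and zero elsewhere. For large dyadic $R$, \eqref{eq:carleson} and a radial lower barrier in the ball $B_{R/2+\tau}(Re_n/2)$ give
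\[
\sup_{B_R}P\le C'P(Re_n/2)\le CC'R\,P(2e_n).
\]
The odd reflection of $P$ is an entire $q$-harmonic function of linear growth. By the $C^{1,\alpha}$ estimate it is affine, so $P=(y_n+\tau)_+$. The gradients converge locally uniformly off the hyperplane and are bounded in $L^q_\loc$. This proves \eqref{eq:linear}.

\emph{Step 4: the clock.} Take $\varphi\in C_c^\infty(\R^n)$ with $\int\varphi(y',y_n)\,dy'=1$ for $|y_n|\le2$, and put $J(t)=\int_{\Omega(t)/r_k}\varphi\,dy$. Step 1 gives $J=\text{const}+\tau_k+o(1)$. Definition~\ref{def:local}(ii) and \eqref{eq:linear} give
\[
r_kJ'(t)=-\lambda_k^{q-1}\int A(\nabla P_k)\cdot\nabla\varphi\,dy=\lambda_k^{q-1}(1+o(1)).
\]
So a primitive of $\lambda_k^{q-1}$ equals $r_k(\tau_k+o(1))$ on $I_k$. With this clock, \eqref{eq:geoflat} and \eqref{eq:linear} show that the solution is $o(1)$-flat in $B_{r_k}$. Proposition~\ref{prop:flat} completes the proof.
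\end{proof}

\subsection{Collision points}\label{ss:coll}

\begin{proposition}\label{prop:collision}
If $\theta(0,r)\to0$, then the $(n-1)$-dimensional density of $m_0$ at the origin exists and equals $2$. Moreover,
\begin{equation}\label{eq:clean}
T(y)\le T(0)+o(|y|).
\end{equation}
\end{proposition}

\begin{proof}
Every point $y$ is within distance $o(|y|)$ of $\Omega(T(0))$. Since $T$ is Lipschitz, \eqref{eq:clean} follows.

Let $r_k\to0$. For each integer $j\ge3$ and large $k$, choose $t_k^j<T(0)$ such that $K(t_k^j)$ occupies the fraction $1/j$ of $B_{r_k}$. Along a diagonal subsequence we have blow-ups $(u^j,S^j,K^j)$. Each $K^j$ contains the origin and occupies the fraction $1/j$ of $B_1$, so it is a slab of width $O(1/j)$. The slabs are nested, so they have a common normal $e$.

The convex function $u^j$ is constant on $K^j$, and hence depends only on $y\cdot e$. Its equation gives $|\nabla u^j|=\dist(\cdot,K^j)$. By Proposition~\ref{prop:blowup}(a) and (b), also $S^j=\dist(\cdot,K^j)$.

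Fix $R$ and let $S'$ be a blow-up for the times $t_k'=\sup_{B_{Rr_k}}T$. By Proposition~\ref{prop:blowup}(c), the nonnegative function $S'-S^j$ has oscillation $O(1/j)$. By part (b), it vanishes somewhere. Letting $j\to\infty$, we find $S'=|y\cdot e|$.

Since $T$ is Lipschitz, \eqref{eq:good} gives $m_1(B_{Rr_k}\times[0,t_k'])=o(r_k^{n-1})$. For $\zeta\in C_c^\infty(B_R)$, Proposition~\ref{prop:m}(b) therefore yields
\[
r_k^{1-n}\int\zeta(x/r_k)\,dm_0(x)\longrightarrow\int|y\cdot e|\,\Delta\zeta\,dy=2\int_{e^\perp}\zeta\,d\cH^{n-1}.
\]
Every sequence $r_k\to0$ has a subsequence with this property, so the density equals $2$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
Let $\Sigma'=(\Sigma\cap D)\setminus N$. By Proposition~\ref{prop:regular}, $\theta(x,r)\to0$ for every $x\in\Sigma'$. Since $\cH^{n-1}(N)=0$ and $D\Subset U$ is arbitrary, this proves (2).

By Proposition~\ref{prop:collision}, $m_0$ has density $2$ at every point of $\Sigma'$. Theorem~\ref{thm:gmt}(a) gives $\cH^{n-1}\le m_0/2$ on $\Sigma'$, so $\cH^{n-1}(\Sigma\cap D)<\infty$. By Besicovitch's differentiation theorem, the restriction of $m_0$ to $\Sigma'$ still has density $2$ almost everywhere. Theorem~\ref{thm:gmt}(b) then shows that $\Sigma\cap D$ is rectifiable.

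To see that $\Sigma$ is bounded, we use \eqref{eq:sandwich}, in which $\varrho_2-\varrho_1\to0$ as $t\to\infty$. Given $x_0$, change the clock with $\lambda=|\Phi'(\varrho_1(t))|$, so that the new time is $\varrho_1(t)-|x_0|$. Then \eqref{eq:sandwich} shows that the solution is $o(1)$-flat in $B_1(x_0)$ as $|x_0|\to\infty$. Proposition~\ref{prop:flat} completes the proof of (1).

For (3), fix $\kappa>0$ and let
\[
E_j=\{x\in\Sigma':T(y)\le T(x)+\kappa|y-x|\text{ for all }y\in U\text{ with }|y-x|<1/j\}.
\]
By \eqref{eq:clean} these sets increase to $\Sigma'$. On any subset of $E_j$ of diameter less than $1/j$, the function $T$ is $\kappa$-Lipschitz. Theorem~\ref{thm:gmt}(c) gives
\[
\int^*\cH^{n-2}(E_j\cap\Gamma(t))\,dt\le C\kappa\,\cH^{n-1}(\Sigma').
\]
Let $j\to\infty$ and then $\kappa\to0$. We find that $\cH^{n-2}(\Sigma'\cap\Gamma(t))=0$ for almost every $t$. The same holds with $N$ in place of $\Sigma'$, because $\cH^{n-1}(N)=0$ and $T$ is locally Lipschitz. \qed

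\begin{proof}[Proof of Corollary~\ref{cor:plane}]
Since $\cH^0$ is the counting measure, the first statement is Theorem~\ref{thm:main}(3).

Assume the interior ball condition with a small radius $a$, and let $B_a(z)\subset\Omega_0$ touch $\partial\Omega_0$. By \eqref{eq:basic}, $p$ has a positive lower bound on $B_{a/2}(z)$, uniformly in $z$ and in $t>0$. For a small constant $\lambda$ and small times, apply Lemma~\ref{lem:cp} in the annulus $a/4<|x-z|<2a$ to the barrier
\[
\lambda\big(\Phi(x-z)-\Phi(\varrho(t))\big)_+,\qquad|B_{\varrho(t)}|=|B_a|+\lambda^{q-1}t.
\]
It shows that $T(x)\to0$ as $x\to\partial\Omega_0$. Hence $\overline{\Omega_0}\cup\{T<t\}$ is an open set with boundary $\Gamma(t)$, and $\{s\le T\le t\}$ is compact for $0<s\le t$. The bounded null set $T(\Sigma)$ is therefore closed in $(0,\infty)$. At all other times $\Gamma(t)$ is a compact smooth one-dimensional submanifold of the plane.
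\end{proof}

\appendix
\section{Analysis Preparations}\label{sec:appendix}

\subsection{Nonlinear potential theory}
We use the comparison principle, Harnack's inequality and the interior $C^{1,\alpha}$ estimate for $q$-harmonic functions, and their smoothness where the gradient does not vanish. A nonnegative $q$-subharmonic function $v$ in $B_{3r/2}$ satisfies
\begin{equation}\label{eq:sub}
\sup_{B_r}v^q+r^{q-n}\int_{B_r}|\nabla v|^q\,dx\le Cr^{-n}\int_{B_{3r/2}}v^q\,dx.
\end{equation}
See \cite{HKM,DiB} for these facts.

\begin{theorem}[Kilpel\"ainen--Mal\'y \cite{KM}]\label{thm:KM}
Let $v\ge0$ be $q$-superharmonic in $B_{3r}(x_0)$ and let $\mu=-\Delta_qv$. Then $v(x_0)\le C\inf_{B_r(x_0)}v+C\cW(2r)$, where
\begin{equation}\label{eq:wolff}
\cW(r)=\int_0^r\big(s^{q-n}\mu(B_s(x_0))\big)^{1/(q-1)}\frac{ds}s.
\end{equation}
\end{theorem}

The theorem is usually stated for $q\le n$. The case $q>n$ follows by adding dummy variables, which changes the upper bound only by a constant factor.

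\subsection{Geometric measure theory}
The $k$-dimensional density of a measure $\mu$ at $x$ is the limit, as $r\to0$, of $\mu(B_r(x))$ divided by the volume of the $k$-dimensional ball of radius $r$.

\begin{theorem}\label{thm:gmt}
Let $\mu$ be a Radon measure and let $E$ be a Borel set in a Euclidean space.
\begin{enumerate}[(a)]
\item \cite[Theorem 2.56]{AFP} If the upper $k$-density of $\mu$ is at least $\kappa$ on $E$, then $\mu(E)\ge\kappa\cH^k(E)$.
\item \cite{Pre} If the $k$-density of $\mu$ exists and is positive and finite $\mu$-almost everywhere, then $\mu$ is carried by a countably $k$-rectifiable set.
\item \cite[2.10.25]{Fed} If $f:E\to\R$ is $L$-Lipschitz, then $\int^*\cH^{k-1}(E\cap\{f=t\})\,dt\le C_kL\,\cH^k(E)$.
\end{enumerate}
\end{theorem}

\subsection{A Schauder estimate}
Let $0<\alpha<1$ and $a_0=\operatorname{diag}(1,\dots,1,q-1)$. We write $\|\cdot\|_{k,\alpha;r}$ for the supremum over $|t|<r$ of the $C^{k,\alpha}$ norm on the half-ball $B_r^+=B_r\cap\{x_n>0\}$. The coefficients below need only be measurable in time.

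\begin{lemma}\label{lem:schauder}
There is $\kappa(n,q,\alpha)>0$ with the following property. Let $r\le1$, $\|a-a_0\|_{0,\alpha;r}\le\kappa$ and $\|v\|_{1,\alpha;r}<\infty$. Suppose that
\[
\Div(a\nabla v+F)=0\ \text{ in }B_r^+,\qquad\partial_tv=(a\nabla v+F)\cdot e_n\ \text{ on }\{x_n=0\},
\]
where the first equation holds at every time and the second holds in integrated form. Then for $r'<r$,
\[
\|v\|_{1,\alpha;r'}\le C_{r,r'}\big(\|v\|_{L^\infty}+\|F\|_{0,\alpha;r}\big).
\]
\end{lemma}

\begin{proof}
Let $\zeta$ be a space-time cutoff. The function $w=\zeta v$ solves $\Div(a_0\nabla w)=\Div F_1+f$ in the half-space and $\partial_tw-(q-1)\partial_nw=\gamma$ on its boundary, where
\[
F_1=(a_0-a)\nabla w+va\nabla\zeta-\zeta F,\qquad f=\nabla\zeta\cdot(a\nabla v+F),\qquad\gamma=v\,\partial_t\zeta-F_1\cdot e_n.
\]
At each time let $w_1$ be the decaying solution of the same elliptic equation with zero boundary values. The elliptic Schauder estimate gives $\|\nabla w_1\|_{C^\alpha}\le C(\|F_1\|_{C^\alpha}+\|f\|_{L^\infty})$. The difference $w-w_1$ is the Poisson extension of the trace $\phi$ of $w$. Hence
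\[
\partial_t\phi+\sqrt{q-1}\,(-\Delta_{x'})^{1/2}\phi=\gamma+(q-1)\partial_nw_1.
\]
On frequencies of size $2^j$, the semigroup of this equation has norm at most $Ce^{-c2^jt}$ on $L^\infty$. Duhamel's formula therefore gains one derivative in H\"older spaces, and
\[
\sup_t\|w\|_{C^{1,\alpha}}\le C\sup_t\big(\|F_1\|_{C^\alpha}+\|f\|_{L^\infty}+\|\gamma\|_{C^\alpha}\big).
\]
For small $\kappa$, the term $(a_0-a)\nabla w$ is absorbed. What remains on the right is the $C^\alpha$ norm of $F$ and the $C^1$ norm of $v$. The latter is reduced to $\|v\|_{L^\infty}$ by interpolation and iteration over nested cylinders.
\end{proof}

\end{document}
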